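\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\smparagraph}[1]{\par\addvspace{0.2cm}\noindent\textbf{#1}}
\newenvironment{highlight}{\begin{tcolorbox}[arc=0pt,boxrule=0.8pt,colback=black!7,colframe=black]}{\end{tcolorbox}}

\title{Estimating Matching Size with Little Memory:\\ Near-Optimal Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the edges of an $n$-vertex graph arrive in a stream, and all we want is the \emph{size} of its maximum matching up to a factor $\alpha$. Storing a maximal matching gives $\alpha=2$ with $O(n\log n)$ bits. Whether a constant factor can be achieved with much less memory has been asked for over a decade, and even $\polylog n$ bits had not been ruled out.

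We show that every randomized algorithm needs $\widetilde\Omega(n/\alpha^2)$ bits. This matches the one-pass algorithm of Assadi, Khanna, and Li up to logarithmic factors. The bound continues to hold with $\polylog n$ passes and under vertex arrivals. When edges can also be deleted, we show that any constant or polylogarithmic factor needs $\widetilde\Omega(n^2)$ bits in one pass. In both models, then, a constant-factor estimate takes essentially as much space as a constant-factor matching.

Our main tool is a lemma about two-party protocols that communicate too little to solve set disjointness: the high-order differences of their acceptance probability, viewed as a function of the intersection size, are exponentially small. This lets us use moment matching, a method for proving lower bounds on sampling, against arbitrary streaming algorithms.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

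We study the \emph{matching size estimation} problem. The edges of a graph $G$ are presented one at a time to an algorithm with $S$ bits of memory. Let $\mu(G)$ be the size of a maximum matching. The algorithm is an \emph{$\alpha$-estimator} if, with probability at least $2/3$, it outputs a number $\widetilde\mu$ with
\[
\mu(G)/\alpha\le\widetilde\mu\le\mu(G).
\]
The stream is \emph{insertion-only} if edges only arrive, and \emph{dynamic} if they may also be deleted. It helps to think of $\alpha$ as a large constant. To \emph{find} an $\alpha$-approximate matching in one pass then takes $\widetilde\Theta(n)$ bits in insertion-only streams and $\widetilde\Theta(n^2)$ bits in dynamic streams \cite{AKLY16,DK20}. The question is whether an estimate, which has only $O(\log n)$ bits, is any cheaper.

\smparagraph{Motivation.} Our starting point is the work of Behnezhad, Derakhshan, and Hajiaghayi \cite{BDH20} on stochastic matching. They proved that if the edges of a graph survive independently with probability $p$, then a subgraph of degree $O_{\varepsilon,p}(1)$ retains a $1-\varepsilon$ fraction of the expected matching size. Their conjecture that polynomial degree suffices has since been proved \cite{Beh26}; see \cite{DGY26} for weighted graphs. Such a sparsifier has about $n$ edges, as it must if it is to contain a large matching. We ask how small a summary can be when only the \emph{value} has to be preserved.

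A central observation in \cite{BDH20}, which also underlies the Ruzsa--Szemer\'edi barrier of \cite{AKL16}, is that the matching size depends on how the availabilities of vertices are correlated, and not just on their marginals. We take this to an extreme. We build two stochastic graphs with very different matching sizes in which the neighborhood of a vertex has the same correlations up to order $\log n$.

\smparagraph{Related work.} Very little memory suffices in special cases. If the edges arrive in random order, a polylogarithmic factor is achievable in polylogarithmic space \cite{KKS14,KMNT20}. For graphs of bounded arboricity, a constant factor is achievable in sublinear \cite{EHLMO15} and even polylogarithmic space \cite{CJMM17}. For general graphs in arbitrary order, Assadi, Khanna, and Li \cite{AKL17} gave one-pass $O(\alpha)$-estimators, for $\alpha\le\sqrt n$, that use $\widetilde O(n/\alpha^2)$ bits in insertion-only streams and $\widetilde O(n^2/\alpha^4)$ bits in dynamic streams.

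The known randomized lower bounds for insertion-only streams concern factors close to one. A factor below $3/2$ needs $\Omega(\sqrt n)$ bits \cite{EHLMO15}, and a factor $1+\varepsilon$ needs $n^{1-O(\varepsilon)}$ bits \cite{BS15}. Stronger and multi-pass bounds in this regime appear in \cite{AKL17,AKSY20,AN21,AS23}, and deterministic algorithms are treated in \cite{CK16}. For randomized algorithms and $\alpha\ge2$, we know of no earlier bound that exceeds $\polylog n$. In dynamic streams, the best bound we know of for large constant $\alpha$ is $\Omega(n/\alpha^2)$ \cite{AKL17}.

\smparagraph{Our results.} We determine the space complexity in insertion-only streams up to logarithmic factors.

\begin{highlight}
\begin{theorem}\label{thm:main}
Let $1\le\alpha\le\sqrt n/\log^6 n$. If an $\alpha$-estimator makes $\ell$ passes over an insertion-only stream and uses $S$ bits, then
\[
\ell\cdot S=\Omega\Big(\frac{n}{\alpha^2\log^8 n}\Big).
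\]
This holds for bipartite graphs in which the left vertices arrive one at a time with all of their edges, even in a uniformly random order.
\end{theorem}
\end{highlight}

So the algorithm of \cite{AKL17} is optimal up to logarithmic factors for all $\alpha$ between a large constant and $\sqrt n$, and it remains so among algorithms with $\polylog n$ passes. With deletions, the cost becomes quadratic.

\begin{highlight}
\begin{theorem}\label{thm:dynamic}
Let $1\le\alpha\le n^{1/6}$. Every one-pass $\alpha$-estimator for dynamic streams uses
\[
\Omega\Big(\frac{n^2}{\alpha^{10}\log^{10}n}\Big)
\]
bits. This holds for bipartite graphs in which every edge is inserted at most once and all insertions precede all deletions.
\end{theorem}
\end{highlight}

For $\alpha=\polylog n$, this is within a polylogarithmic factor of storing the whole graph. By K\H{o}nig's theorem, both bounds also apply to estimating the size of a minimum vertex cover. With $\alpha/p$ in place of $\alpha$, they apply to estimating the stochastic optimum of \cite{BDH20} as well, since that optimum lies between $p\cdot\mu(G)$ and $\mu(G)$.

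\begin{remark}
We have not optimized the powers of $\log n$. For polynomially large $\alpha$, Theorem~\ref{thm:dynamic} does not match the upper bound $\widetilde O(n^2/\alpha^4)$, and we leave the right exponent of $\alpha$ open.
\end{remark}

\smparagraph{The instance.} A hidden $\Theta(1/\alpha)$ fraction of the right vertices are \emph{hubs}, and the others are \emph{free}. Every left vertex is adjacent to about half of the hubs. Among these edges it may also have a few edges to free vertices. The hubs contribute little to a matching, so what matters is how many left vertices have at least one free neighbor.

\smparagraph{The barrier of few players.} If the edges are divided among $m$ players, the largest of their $m$ matching sizes is an $m$-estimate. A lower bound for large $\alpha$ must therefore involve many players. We use $n$ players, one for each left vertex, and change their inputs one at a time. Each change is a two-party problem, but we must then show that it is detected with advantage $o(1/n)$. The \emph{Flatness Lemma} (Lemma~\ref{lem:flat}) provides bounds of this strength.

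\smparagraph{Organization of the paper.} Section~\ref{sec:techniques} outlines the ideas and their sources, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:setup} defines the instance and states the Flatness Lemma. We derive Theorem~\ref{thm:main} from the lemma in Section~\ref{sec:analysis} and prove the lemma in Section~\ref{sec:flatproof}. Section~\ref{sec:dynamic} proves Theorem~\ref{thm:dynamic}. Standard arguments are collected in Section~\ref{sec:deferred}.

\section{Our Techniques}\label{sec:techniques}

Give each left vertex $u$ a \emph{rate} $\rho_u$, and let it have $n\rho_u$ free neighbors in expectation. If most rates are $0$, the matching is small. If most rates are $1/n$, it has linear size.

\smparagraph{Matching the moments.} The two extreme cases are easy to tell apart: sample a right vertex and look at its degree. To defeat this test we can give a few left vertices a large rate, so that the average rate is the same in both cases. An algorithm that watches about $\sqrt n$ right vertices then sees pairs of free vertices with a common neighbor, and learns the second moment of the rates. Larger samples reveal higher moments. We therefore draw the rates from two distributions $\nu_0$ and $\nu_1$ that are concentrated on $0$ and on $1/n$ respectively, and whose moments of order less than $k\approx\log n$ agree. This is the method used to prove sample lower bounds for support size \cite{RRSS09,VV11}. We obtain $\nu_0,\nu_1$ by duality with polynomial approximation, as in \cite{WY19}.

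\smparagraph{From sampling to streaming.} Equal moments fool polynomials of low degree. It is thus enough to show that the acceptance probability of a streaming algorithm, as a function of a single rate $\rho_u$, is within $O(n^{-2})$ of such a polynomial. Let Alice hold the neighborhood of $u$, and let Bob hold the set of free vertices. Bob can generate the rest of the graph, and $\rho_u$ controls the size of the intersection of the two sets. The Flatness Lemma says that the $k$-th finite difference of a short protocol's acceptance probability is at most $4^{-k}$. By duplicating coordinates we get this for all the step sizes we need, and a classical smoothing argument then produces the polynomial.

The two factors of $\alpha$ in Theorem~\ref{thm:main} have different sources. There are only $n/\alpha$ hubs to hide among. In addition, the moments can be matched only if some left vertices have about $\alpha$ free neighbors, and these are $\alpha$ times easier to notice.

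\smparagraph{Proving flatness.} Razborov \cite{Raz03} also approximated acceptance probabilities by polynomials in the intersection size. His argument applies to quantum protocols, and so does the XOR lemma of Sherstov \cite{She12}. On a universe of size $N$ such arguments stop at about $\sqrt N$ bits, whereas we need $N/\polylog N$. Our lemma is closer in spirit to the classical direct product theorem of Klauck \cite{Kla10}, the XOR lemma of Iyer and Rao \cite{IR24}, and, for $k=1$, the small-advantage bounds of \cite{BM13,GW16}.

We give a direct proof using $k$ copies of the input distribution of \cite{Raz92}. Each rectangle of the protocol makes a signed contribution to the $k$-th difference. A rectangle that has located all $k$ intersections can contribute a lot, but its contribution is positive. Since the contributions sum to zero, it suffices to bound the \emph{negative} ones. A negative contribution forces one player to put substantial weight on a zero in some special coordinate. That coordinate then looks like a random one to the other player, and we can remove it at a large gain and apply induction.

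\smparagraph{Deletions.} With $\widetilde O(n)$ bits an algorithm can identify the hubs by their degrees and store the whole neighborhood of a left vertex. Theorem~\ref{thm:dynamic} therefore needs a second level of hiding. We use a sparse version of the instance, in which the role of the hubs is played by vertices of moderate degree. We then bury it in a dense random graph, most of which is deleted afterwards. Hiding a sparse instance among dense edges with a small vertex cover follows \cite{AKL17}, and the insert-then-delete game follows \cite{DK20}. The new step is an integration by parts. It converts $k$ derivatives in one row of the adjacency matrix, which an algorithm can afford to store, into derivatives at $k$ random entries.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.} Our graphs are bipartite with sides $U$ and $W$, each of size $n$, where $n$ is sufficiently large. We write $\log$ for the logarithm in base two, $[k]=\{1,\dots,k\}$, $a_-=\max\{-a,0\}$, and $\delta_z$ for the point mass at $z$. The $k$-th difference of a function $F$ with step $h$ is
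\[
\Delta_h^kF(\rho)=\sum_{j=0}^k(-1)^{k-j}\binom kjF(\rho+jh).
\]

\smparagraph{The setting.} A streaming algorithm has an $S$-bit state and free access to a random string. Its transitions are arbitrary functions of the state, the current update, and that string. We say that an $\alpha$-estimator \emph{accepts} if its output is at least $n/(4\alpha)$.

A \emph{$c$-bit protocol} is a two-party public-coin protocol that exchanges at most $c$ bits, including its one-bit output. Once the coins are fixed, it partitions the input pairs into at most $2^c$ rectangles, and the output is constant on each of them.

We use the following form of the level-one inequality (cf.\ \cite{Tal96}). It is proved in Section~\ref{sec:deferred}.

\begin{lemma}\label{lem:level}
Let $z_1,\dots,z_r$ be independent bits with $\Pr[z_i=1]\in[1/4,3/4]$. For $f:\{0,1\}^r\to[-1,1]$, define $D_if=\frac12\big(\E[f\mid z_i=1]-\E[f\mid z_i=0]\big)$. Then for every $\gamma>0$,
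\[
\frac1r\sum_{i=1}^r|D_if|\le\gamma\,\E|f|+4e^{-\gamma^2r/4}.
\]
\end{lemma}

\section{The Instance and Basic Definitions}\label{sec:setup}

Both theorems use the following parameters.

\begin{highlight}
\textbf{Setting $k$, $\sigma$, and $\tau$:}
\[
k=\lceil\log n\rceil,\qquad \sigma=\frac1{32\alpha},\qquad \tau=\frac{k^2}{\sigma n}.
\]
\end{highlight}

Here $\sigma$ is the fraction of hubs, and all rates lie in $[0,\tau]$. In the range of $\alpha$ in either theorem we have $\sigma n\to\infty$ and $1/n\le\tau\le\sigma/4$.

\subsection{Two Distributions on Rates}

\begin{lemma}\label{lem:moments}
There are probability distributions $\nu_0,\nu_1$ on $[0,\tau]$ such that:
\begin{enumerate}
\item $\nu_0(\{0\})\ge1-\sigma$ and $\nu_1(\{1/n\})\ge1-\sigma$.
\item $\int g\,d\nu_0=\int g\,d\nu_1$ for every polynomial $g$ of degree less than $k$.
\end{enumerate}
\end{lemma}

The proof is in Section~\ref{sec:deferred}. We use the second property as follows.

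\begin{definition}
A continuous function $F:[0,\tau]\to\mathbb R$ is \emph{nearly polynomial} if there is a polynomial $g$ of degree less than $k$ with $|F-g|\le3\cdot4^{-k}$ on $[0,\tau]$.
\end{definition}

\begin{observation}\label{obs:hybrid}
Let $a:[0,\tau]^U\to[0,1]$ be continuous. Suppose that $a$ is nearly polynomial in each variable, for every fixing of the other variables. Then $|\E_{\nu_1^U}[a]-\E_{\nu_0^U}[a]|\le6/n$.
\end{observation}
\begin{proof}
Replace $\nu_0$ by $\nu_1$ in one variable at a time. By Lemma~\ref{lem:moments} part 2, each replacement changes the expectation by at most $6\cdot4^{-k}\le6/n^2$.
\end{proof}

\subsection{The Graph}\label{sec:graph}

For $\rho\in[0,\sigma/2]$, define a distribution $\pi_\rho$ on pairs of bits $(x,y)$ by
\[
\pi_\rho(1,1)=\rho,\qquad \pi_\rho(0,1)=1-\sigma-\rho,\qquad \pi_\rho(1,0)=\frac\sigma2-\rho,\qquad \pi_\rho(0,0)=\frac\sigma2+\rho.
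\]
The bit $x$ indicates an edge, and the bit $y$ indicates that its right endpoint is free. Note that $\Pr[y=0]=\sigma$ for every $\rho$.

\begin{highlight}
\textbf{The graph for rates $(\rho_u)_{u\in U}\in[0,\tau]^U$.} Independently make each $w\in W$ a \emph{hub} with probability $\sigma$, and \emph{free} otherwise. Then include each edge $uw$ independently, with probability $\frac12-\frac{\rho_u}{\sigma}$ if $w$ is a hub and $\frac{\rho_u}{1-\sigma}$ if $w$ is free.
\end{highlight}

Thus, for a fixed $u$, the $n$ pairs (``$uw$ is an edge'', ``$w$ is free'') are independent with law $\pi_{\rho_u}$. To bound the matching size we need a simple fact, proved in Section~\ref{sec:deferred}.

\begin{claim}\label{cl:random}
Let $U'\subseteq U$ and $W'\subseteq W$ have size at least $3n/4$. If each pair in $U'\times W'$ is an edge independently with probability at least $1/n$, then with probability $1-o(1)$ there is a matching of size at least $n/4$.
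\end{claim}

\begin{lemma}\label{lem:gap}
An $\alpha$-estimator accepts with probability at most $1/3+o(1)$ if the rates are drawn from $\nu_0^U$, and with probability at least $2/3-o(1)$ if they are drawn from $\nu_1^U$.
\end{lemma}
\begin{proof}
By Chebyshev's inequality, a binomial variable with mean at most $\sigma n$ is at most $2\sigma n$ with probability $1-o(1)$. This applies to the number of hubs, to the number of nonzero rates under $\nu_0^U$, and to the number of rates other than $1/n$ under $\nu_1^U$.

The hubs and the left vertices of nonzero rate form a vertex cover. So under $\nu_0^U$ we have $\mu(G)\le4\sigma n<n/(4\alpha)$ with probability $1-o(1)$. Under $\nu_1^U$, apply Claim~\ref{cl:random} to the left vertices of rate $1/n$ and the free right vertices. It gives $\mu(G)/\alpha\ge n/(4\alpha)$ with probability $1-o(1)$.
\end{proof}

\subsection{The Flatness Lemma}

For $X,Y\in\{0,1\}^N$, let $|X\wedge Y|$ be the number of coordinates in which both strings have a one.

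\begin{lemma}[Flatness Lemma]\label{lem:flat}
Let $k,c,N$ be positive integers with $c\ge k^2$ and $N\ge10^8k^5c$. Suppose that a $c$-bit protocol accepts each pair $X,Y\in\{0,1\}^N$ with $|X\wedge Y|\le k$ with probability $q(|X\wedge Y|)$, for some function $q$. Then
\[
|\Delta_1^kq(0)|\le4^{-k}.
\]
\end{lemma}

The case $k=1$ already gives the linear lower bound for set disjointness.

\section{The Analysis via the Flatness Lemma}\label{sec:analysis}

Throughout this section, let
\[
c=\Big\lfloor\frac{\sigma^2n}{4\cdot10^8k^8}\Big\rfloor,\qquad N=10^8k^5c.
\]
Since $\alpha\le\sqrt n/\log^6n$, we have $c\ge k^2$ for large $n$. The definition of $\tau$ gives
\begin{equation}\label{eq:room}
Nk\tau\le\sigma/4.
\end{equation}

\begin{lemma}\label{lem:poly}
Consider a $c$-bit protocol with inputs $x,y\in\{0,1\}^W$. Let $F(\rho)$ be its acceptance probability when the pairs $(x_w,y_w)$ are independent with law $\pi_\rho$. Then $F$ is nearly polynomial.
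\end{lemma}

We first show that this lemma implies the theorem, and then prove it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that an $\alpha$-estimator satisfies $2\ell S+1\le c$. Present the graph of Section~\ref{sec:graph} one left vertex at a time, and let $a$ be the acceptance probability as a function of the rates. This function is a polynomial, so it is continuous.

Fix $u\in U$ and all the rates other than $\rho_u$. Give Alice the indicator vector $x$ of the neighborhood of $u$, and give Bob the indicator vector $y$ of the free vertices. The public coins include the algorithm's random string and, if it is random, the order of the left vertices. Bob uses $y$ and further public coins to sample the neighborhoods of all left vertices other than $u$. He runs the algorithm. Whenever $u$ arrives, he sends the state to Alice, who processes the edges of $u$ and returns the state. At the end Bob announces whether the algorithm accepts.

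This is a $c$-bit protocol, and it does not depend on $\rho_u$. By Lemma~\ref{lem:poly}, $a$ is nearly polynomial in $\rho_u$. Observation~\ref{obs:hybrid} now contradicts Lemma~\ref{lem:gap}. Hence $\ell S\ge c/2=\Omega(n/(\alpha^2\log^8n))$.
\end{proof}

\subsection{Small Differences at Every Step Size}

The function $F$ of Lemma~\ref{lem:poly} is defined on $[0,\sigma/2]$, where it is a polynomial of degree at most $n$.

\begin{claim}\label{cl:steps}
For all $\rho\in[0,\tau]$ and $h\in[0,k\tau]$, we have $|\Delta_h^kF(\rho)|\le4^{-k}$.
\end{claim}
\begin{proof}
We construct a protocol for inputs $X,Y\in\{0,1\}^N$. Writing a bar for the bitwise complement, the players form the strings
\[
X'=(X,\overline X,0^N),\qquad Y'=(Y,0^N,\overline Y)
\]
of length $3N$. Let $m=|X\wedge Y|$. Each of $X'$ and $Y'$ has exactly $N$ ones. So among the pairs $(X'_i,Y'_i)$, the patterns $11$, $10$, $01$, and $00$ occur $m$, $N-m$, $N-m$, and $N+m$ times respectively.

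By \eqref{eq:room} we have $Nh\le\sigma/4$. Also $\pi_\rho$ gives mass at least $\sigma/4$ to each of $10$, $01$, and $00$. Therefore
\[
\lambda=\pi_\rho-Nh(\delta_{10}+\delta_{01}+\delta_{00})
\]
is a nonnegative measure of total mass $1-3Nh$. Independently for each $w\in W$, the players use public coins as follows. With probability $3Nh$, they choose a uniform $i\in[3N]$ and set $(x_w,y_w)=(X'_i,Y'_i)$. Otherwise, they draw $(x_w,y_w)$ from $\lambda/(1-3Nh)$. This takes no communication, and the resulting pairs are independent with law
\[
\pi_\rho+mh(\delta_{11}+\delta_{00}-\delta_{10}-\delta_{01})=\pi_{\rho+mh}.
\]
They then run the given protocol on $(x,y)$. It accepts with probability $q(m)=F(\rho+mh)$. Since $\Delta_1^kq(0)=\Delta_h^kF(\rho)$, the claim follows from Lemma~\ref{lem:flat}.
\end{proof}

\subsection{From Small Differences to a Polynomial}

The remaining step is a weak form of Whitney's theorem. We include the standard proof by repeated averaging; see \cite{DL93}.

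\begin{proof}[Proof of Lemma~\ref{lem:poly}]
Let $h$ be the sum of $k$ independent uniform variables on $[0,\tau]$. For $\rho\in[0,\tau]$, define
\[
\widetilde F(\rho)=\sum_{j=1}^k(-1)^{j-1}\binom kj\E_h[F(\rho+jh)].
\]
Then $F(\rho)-\widetilde F(\rho)=(-1)^k\,\E_h[\Delta_h^kF(\rho)]$. By Claim~\ref{cl:steps}, $|F-\widetilde F|\le4^{-k}$ on $[0,\tau]$.

If $v$ is uniform on $[0,\tau]$ and $f$ is continuous, then $\frac{d}{d\rho}\E_v[f(\rho+jv)]=\Delta^1_{j\tau}f(\rho)/(j\tau)$. Applying this $k$ times gives
\[
\widetilde F^{(k)}(\rho)=\sum_{j=1}^k(-1)^{j-1}\binom kj\frac{\Delta^k_{j\tau}F(\rho)}{(j\tau)^k}.
\]
By Claim~\ref{cl:steps} again, $|\widetilde F^{(k)}|\le2^k4^{-k}\tau^{-k}$ on $[0,\tau]$. So on this interval $\widetilde F$ differs from its Taylor polynomial of degree $k-1$ at $0$ by at most $4^{-k}2^k/k!\le2\cdot4^{-k}$. Adding the two errors completes the proof.
\end{proof}

\section{Proof of the Flatness Lemma}\label{sec:flatproof}

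In this section $k,c,N$ are any integers as in Lemma~\ref{lem:flat}. Set
\[
\gamma=\frac1{800k^2},\qquad r=3\cdot10^7k^4c,\qquad \zeta=2^{c+2}e^{-\gamma^2r/4}.
\]
Then $k(2r-1)\le N$ and $\gamma^2r/4\ge10c$. Using $2^{c+2}\le e^{3c}$, $c\ge k^2$, and $\ln(1/\gamma)\le7k$, we get
\begin{equation}\label{eq:zeta}
\zeta\le e^{-7k^2}\le\gamma^k.
\end{equation}

\subsection{Blocks and Contributions of Rectangles}

A \emph{block} consists of $2r-1$ coordinates. A \emph{layout} splits a block into \emph{Alice's part} of size $r-1$, \emph{Bob's part} of size $r-1$, and one \emph{special} coordinate. Consider inputs made of $j\le k$ blocks, and let $\omega$ consist of independent uniform layouts of these blocks.

Given $\omega$ and a set $Z\subseteq[j]$, Alice's random input is uniform on her parts and zero on Bob's parts. Its special bit in block $b$ is one exactly when $b\in Z$. Given $Z'\subseteq[j]$, Bob's random input is defined symmetrically and drawn independently. The two inputs then have exactly $|Z\cap Z'|$ common ones.

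For a rectangle $R=\mathcal X\times\mathcal Y$, let $A_R(Z)$ be the probability that Alice's input lies in $\mathcal X$, and let $B_R(Z')$ be the probability that Bob's input lies in $\mathcal Y$. Both depend on $\omega$. For any function $B$ on the subsets of $[j]$ and any $T\subseteq[j]$, write
\[
\nabla_TB=2^{-|T|}\sum_{Z\subseteq T}(-1)^{|T\setminus Z|}B(Z).
\]
Thus $\nabla_T$ takes a halved difference in each special bit of $T$ and sets the other special bits to zero.

\begin{definition}
Let $\Phi_j$ be the maximum of
\[
\E_\omega\sum_R|\nabla_{[j]}A_R|\cdot|\nabla_{[j]}B_R|
\]
over all partitions of the pairs of $j$-block inputs into at most $2^c$ rectangles $R$. In particular, $\Phi_0=1$.
\end{definition}

\begin{lemma}\label{lem:phi}
For $0\le j\le k$, we have $\Phi_j\le16^{-j}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Use $k$ blocks, and set the remaining coordinates of both inputs to zero. For all $Z,Z'\subseteq[k]$,
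\[
q(|Z\cap Z'|)=\E\sum_{R\text{ accepting}}A_R(Z)B_R(Z'),
\]
where the expectation is over $\omega$ and the public coins. Multiply by $(-1)^{|Z|+|Z'|}$ and sum over $Z$ and $Z'$.

On the left, group the terms by $V=Z\cap Z'$. An element outside $V$ lies in neither set, only in $Z$, or only in $Z'$, and the signs of these three options sum to $-1$. So the left side becomes $\sum_V(-1)^{k-|V|}q(|V|)=\Delta_1^kq(0)$. The right side becomes
\[
4^k\,\E\sum_{R\text{ accepting}}\nabla_{[k]}A_R\cdot\nabla_{[k]}B_R,
\]
whose absolute value is at most $4^k\Phi_k\le4^{-k}$.
\end{proof}

It remains to prove Lemma~\ref{lem:phi}, for which we need two claims.

\subsection{Removing a Block}

The first claim gains a factor $\gamma$ from every block in which one player's special bit is zero.

\begin{claim}\label{cl:peel}
Let $T\subseteq[j]$ and $d=j-|T|$. For every partition into at most $2^c$ rectangles,
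\[
\E_\omega\sum_R|\nabla_{[j]}A_R|\cdot|\nabla_TB_R|\le\gamma^d\Phi_{j-d}+d\zeta.
\]
The same holds with the roles of the players exchanged.
\end{claim}
\begin{proof}
We use induction on $d$. The case $d=0$ is the definition of $\Phi_j$. For $d\ge1$, pick a block $b\notin T$ and fix the layouts of the other blocks.

Fixing the players' strings in block $b$ to $x$ and $y$ restricts each rectangle $R$ to a possibly empty rectangle $R^{x,y}$ on $j-1$ blocks. Alice's side of it depends only on $x$, and Bob's side depends only on $y$. So we may define
\[
f_R(x)=\nabla_{[j]\setminus\{b\}}A_{R^{x,y}},\qquad g_R(y)=\nabla_TB_{R^{x,y}}.
\]
Both functions take values in $[-1,1]$.

Now condition on Bob's part of block $b$. The special coordinate $i$ is uniform among the other $r$ coordinates. Let $x$ be uniform on these $r$ coordinates and zero on Bob's part. Independently, let $y$ be uniform on Bob's part and zero elsewhere. Then
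\[
\nabla_{[j]}A_R=D_if_R,\qquad \nabla_TB_R=\E_y[g_R(y)].
\]
The second identity uses $b\notin T$, and its right side does not depend on $i$. Lemma~\ref{lem:level} therefore gives
\[
\E_i\big[|\nabla_{[j]}A_R|\cdot|\nabla_TB_R|\big]\le\gamma\,\E_{x,y}\big[|f_R(x)|\cdot|g_R(y)|\big]+4e^{-\gamma^2r/4}.
\]
Sum this over $R$. The error terms add up to at most $\zeta$.

For each fixed $(x,y)$, the nonempty rectangles $R^{x,y}$ partition the pairs of $(j-1)$-block inputs, and $T$ omits $d-1$ of these blocks. Also, $(x,y)$ is independent of the other layouts. Averaging over those layouts and applying the induction hypothesis bounds the total by
\[
\gamma\big(\gamma^{d-1}\Phi_{j-d}+(d-1)\zeta\big)+\zeta\le\gamma^d\Phi_{j-d}+d\zeta.\qedhere
\]
\end{proof}

\subsection{Negative Differences}

The second claim says that if the top difference of a nonnegative function is negative, then it is controlled by differences in which some bit is set to zero.

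\begin{claim}\label{cl:negative}
Let $1\le j\le k$, and let $B$ be a nonnegative function on the subsets of $[j]$. Then
\[
(\nabla_{[j]}B)_-\le3\sum_{T\subsetneq[j]}(3k/2)^{j-|T|}\,|\nabla_TB|.
\]
\end{claim}
\begin{proof}
Let $\kappa=3k$, so that $(1+1/\kappa)^j\le e^{1/3}<3/2$. Choose $T$ to maximize $\kappa^{-|T|}B(T)$. Then $B(Z)\le\kappa^{|Z|-|T|}B(T)$ for every $Z$, and so
\[
2^{|T|}\nabla_TB\ge B(T)-\sum_{Z\subsetneq T}B(Z)\ge\big(2-(1+1/\kappa)^{|T|}\big)B(T)\ge B(T)/2.
\]
If $T=[j]$, this shows that $\nabla_{[j]}B\ge0$, and we are done. Otherwise,
\[
2^j|\nabla_{[j]}B|\le\sum_{Z\subseteq[j]}B(Z)\le\frac{(1+\kappa)^j}{\kappa^{|T|}}B(T)\le\frac32\kappa^{j-|T|}B(T)\le3\kappa^{j-|T|}2^{|T|}\nabla_TB.
\]
Dividing by $2^j$ proves the claim.
\end{proof}

\subsection{The Induction}

\begin{proof}[Proof of Lemma~\ref{lem:phi}]
Let $j\ge1$, assume the lemma for smaller values, and fix a partition into at most $2^c$ rectangles. For all $\omega,Z,Z'$ we have $\sum_RA_R(Z)B_R(Z')=1$, because the two inputs are independent and the pair lies in exactly one rectangle. Taking differences gives $\sum_R\nabla_{[j]}A_R\cdot\nabla_{[j]}B_R=0$. Hence
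\begin{align*}
\sum_R|\nabla_{[j]}A_R\cdot\nabla_{[j]}B_R|&=2\sum_R(\nabla_{[j]}A_R\cdot\nabla_{[j]}B_R)_-\\
&\le2\sum_R\Big(|\nabla_{[j]}A_R|\,(\nabla_{[j]}B_R)_-+(\nabla_{[j]}A_R)_-\,|\nabla_{[j]}B_R|\Big).
\end{align*}
Apply Claim~\ref{cl:negative} to the negative parts, take the expectation over $\omega$, and then apply Claim~\ref{cl:peel}. This gives
\[
\Phi_j\le12\sum_{d=1}^j\binom jd\Big(\frac{3k}2\Big)^d\big(\gamma^d\Phi_{j-d}+d\zeta\big).
\]
We have $\Phi_{j-d}\le16^{d-j}$ by induction, and $\zeta\le\gamma^k\le\gamma^d16^{d-j}$ by \eqref{eq:zeta}. Since $\binom jd\le k^d/d!$ and $24k^2\gamma=0.03$,
\[
16^j\Phi_j\le12\sum_{d\ge1}\frac{(1+d)(0.03)^d}{d!}=12\big(1.03\,e^{0.03}-1\big)<1.\qedhere
\]
\end{proof}

\section{Dynamic Streams}\label{sec:dynamic}

In this section we prove Theorem~\ref{thm:dynamic}. We keep $k,\sigma,\tau,\nu_0,\nu_1$ from Section~\ref{sec:setup}, and now set
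\[
\gamma=\frac{\sigma^4}{256k^4},\qquad r=\Big\lfloor\frac{\sigma n}{2k}\Big\rfloor,\qquad S_0=\frac{\sigma^{10}n^2}{2^{23}k^{10}}.
\]
Suppose for a contradiction that a one-pass $\alpha$-estimator uses $S\le S_0$ bits. Let $\zeta=2^{S+2}e^{-\gamma^2r^2/4}$. Since $r\ge\sigma n/(4k)$, we have $\gamma^2r^2/4\ge2S_0$, and so $\zeta\le4e^{-S_0}$. The assumption $\alpha\le n^{1/6}$ gives $S_0\ge n^{1/3-o(1)}$, $\gamma\ge n^{-2/3-o(1)}$, and $\tau/\sigma=o(1)$. Thus, for large $n$,
\begin{equation}\label{eq:dynpar}
k\zeta\le\gamma^k,\qquad \frac k{n-1}\le\gamma,\qquad \frac{3\tau}\sigma\le\frac14.
\end{equation}

\subsection{The Stream}

\begin{highlight}
\textbf{The stream for a matrix $P\in[0,1/4]^{U\times W}$.} On each side, choose a uniformly random set of $\lfloor\sigma n\rfloor$ hubs. Independently declare each pair $e\in U\times W$ \emph{permanent} with probability $P_e$, \emph{temporary} with probability $1/2$, and \emph{absent} with probability $1/2-P_e$.

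First insert all permanent and temporary pairs. Then delete every temporary pair that has no hub as an endpoint. Both phases use lexicographic order.
\end{highlight}

Let $Q(P)$ be the probability that the estimator accepts this stream. It is a polynomial that is affine in each entry of $P$. For a set $I$ of pairs, let $\partial_IQ$ be its mixed partial derivative in the entries of $I$.

We obtain $P$ from the rates $(\rho_u)$ as follows. Give each $w\in W$ an independent uniform \emph{label} $t_w\in[0,1]$, and let
\begin{equation}\label{eq:kernel}
P_{uw}=\rho_u+(\tau-\rho_u)\,\beta(t_w),\qquad\text{where}\quad\beta(t)=\frac2\sigma\max\Big\{1-\frac t\sigma,\,0\Big\}.
\end{equation}
We have $0\le P_{uw}\le3\tau/\sigma\le1/4$. Vertices with $t_w\ge\sigma$ play the role of free vertices, since $P_{uw}=\rho_u$ for them. Because $\int_0^1\beta=1$, the expected permanent degree of $u$ does not depend on $\rho_u$.

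\begin{lemma}\label{lem:dyngap}
The conclusion of Lemma~\ref{lem:gap} holds for this stream.
\end{lemma}
\begin{proof}
The final graph is covered by the hubs, the right vertices with $t_w<\sigma$, and the left vertices of nonzero rate. Under $\nu_0^U$, this cover has size at most $6\sigma n<n/(4\alpha)$ with probability $1-o(1)$. Under $\nu_1^U$, apply Claim~\ref{cl:random} to the permanent pairs between the left vertices of rate $1/n$ and the right vertices with $t_w\ge\sigma$.
\end{proof}

\subsection{Derivatives at Random Entries}

Fix $u^*\in U$. For distinct $w_1,\dots,w_k\in W$ and arbitrary $u_1,\dots,u_k\in U\setminus\{u^*\}$, let
\begin{equation}\label{eq:I}
I=\{(u^*,w_a):a\in[k]\}\cup\{(u_a,w_a):a\in[k]\}.
\end{equation}
This is a set of $2k$ distinct pairs.

\begin{lemma}\label{lem:entries}
Let $(w_1,\dots,w_k)$ be a uniform tuple of distinct vertices of $W$. Independently, let $u_1,\dots,u_k$ be independent and uniform in $U\setminus\{u^*\}$. Then for every fixed $P\in[0,1/4]^{U\times W}$,
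\[
\E_I|\partial_IQ(P)|\le2(32\gamma)^k.
\]
\end{lemma}
\begin{proof}
By the triangle inequality we may fix the algorithm's random string. Let $X_e$ indicate that $e$ is inserted. These bits are independent of each other and of the hubs, and $\Pr[X_e=1]=1/2+P_e\in[1/2,3/4]$. For each memory state $M$, let $f_M(X)$ indicate that the algorithm is in state $M$ after the insertions.

\smparagraph{Choosing boxes.} Let $J\subseteq[k]$ be the set of indices $a$ with $u_a\notin\{u_1,\dots,u_{a-1}\}$, and let $j=|J|$. For each $a\in J$ we place the pair $e_a=(u_a,w_a)$ in a box $K_a=U_a\times W_a$. The set $U_a$ consists of $u_a$ and $r-1$ left hubs outside $\{u^*,u_1,\dots,u_k\}$. The set $W_a$ consists of $w_a$ and $r-1$ right hubs outside $\{w_1,\dots,w_k\}$. All these hubs are chosen uniformly without replacement. There are enough of them by the choice of $r$.

Let $K=\bigcup_{a\in J}K_a$ and $L=I\setminus\{e_a:a\in J\}$. The boxes are disjoint, $L$ is disjoint from $K$, and every pair of $K_a$ other than $e_a$ has a hub as an endpoint.

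Averaged over the hubs, this construction is invariant under permutations of $U\setminus\{u^*\}$ and of $W$. So, given only $J$ and the boxes, the pairs $e_a$ are independent and uniform in their boxes.

\smparagraph{Reducing to the memory state.} The derivative $\partial_IQ$ is an alternating sum of acceptance probabilities. It ranges over all ways of forcing each pair of $I$ to be permanent (sign $+$) or absent (sign $-$). Fix the hubs, the boxes, the forced states on $L$, and the states of all pairs outside $K\cup L$. This determines the list of deletions, because no pair of $K$ is deleted. So acceptance now depends only on the state $M$. It also determines the restriction $X_{\rm out}$ of $X$ to the pairs outside $K$.

Let $\mathcal Df_M(X_{\rm out})$ be the result of applying to $f_M$, for each $a\in J$, the operator $D_{e_a}$ of Lemma~\ref{lem:level} on the bits of $K_a$. The alternating sum over the pairs $e_a$ of the probability of reaching $M$ equals $2^j\mathcal Df_M(X_{\rm out})$. Each value of each bit $X_e$ has probability at least $1/4$. Hence, for a nonnegative function of $X_{\rm out}$, the sum over the forced values on $L$ is at most $4^{|L|}$ times the expectation over these values. Since $4^{|L|}2^j=4^{2k-j}2^j\le16^k$, we obtain
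\begin{equation}\label{eq:tostate}
\E_I|\partial_IQ(P)|\le16^k\;\E\sum_M|\mathcal Df_M(X_{\rm out})|.
\end{equation}
On the right, $X$ has its original product law and is independent of $J$, the boxes, and the pairs $e_a$. The hubs and the set $L$ no longer appear.

\smparagraph{Removing the boxes.} Condition on $J$ and the boxes. Apply Lemma~\ref{lem:level} to one box at a time, with its $r^2$ bits and its uniform pair $e_a$. All the functions involved take values in $[-1,1]$. Each application removes one operator $D_{e_a}$, gains a factor $\gamma$, and adds an error of at most $\zeta$ after summing over the $2^S$ states. Since $\sum_Mf_M=1$, the conditional expectation in \eqref{eq:tostate} is at most $\gamma^j+j\zeta$. By \eqref{eq:dynpar} this is at most $2\gamma^j$.

Finally, given $u_1,\dots,u_{a-1}$, the vertex $u_a$ repeats one of them with probability at most $k/(n-1)\le\gamma$. Therefore $\E[\gamma^j]\le(2\gamma)^k$, and the lemma follows.
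\end{proof}

\subsection{From One Row to Random Entries}

\begin{lemma}\label{lem:dynpoly}
Fix all the rates other than $\rho=\rho_{u^*}$. Let $F(\rho)=\E[Q(P)]$, where $P$ is given by \eqref{eq:kernel} and the expectation is over the labels. Then $F$ is nearly polynomial.
\end{lemma}
\begin{proof}
We have $\partial P_{u^*w}/\partial\rho=1-\beta(t_w)$. As $Q$ is affine in each entry,
\[
F^{(k)}(\rho)=\sum_{w_1,\dots,w_k\text{ distinct}}\E\Big[\prod_{a=1}^k\big(1-\beta(t_{w_a})\big)\cdot\partial_{\{(u^*,w_a):a\in[k]\}}Q(P)\Big].
\]
Let $\psi(t)=\int_0^t(\beta(s)-1)\,ds$. Then $\psi(0)=\psi(1)=0$ and $|\psi|\le1$. For every Lipschitz function $g$, integration by parts gives
\[
\int_0^1(1-\beta(t))\,g(t)\,dt=\int_0^1\psi(t)\,g'(t)\,dt.
\]
Apply this to each of $t_{w_1},\dots,t_{w_k}$. The label $t_{w_a}$ affects only column $w_a$ of $P$. The entry $(u^*,w_a)$ of that column has already been differentiated, so it no longer appears. With $I$ as in \eqref{eq:I}, the chain rule yields
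\[
F^{(k)}(\rho)=\sum_{w_1,\dots,w_k\text{ distinct}}\ \sum_{u_1,\dots,u_k\ne u^*}\E\Big[\prod_{a=1}^k\psi(t_{w_a})\,(\tau-\rho_{u_a})\,\beta'(t_{w_a})\cdot\partial_IQ(P)\Big].
\]
There are at most $n^{2k}$ terms, and $|\beta'|\le2/\sigma^2$ almost everywhere. Bound the product by $(2\tau/\sigma^2)^k$ in absolute value, and apply Lemma~\ref{lem:entries} for each fixed choice of the labels. Since $n\tau=k^2/\sigma$, for all $\rho\in[0,\tau]$ we get
\[
\tau^k|F^{(k)}(\rho)|\le\Big(\frac{2n^2\tau^2}{\sigma^2}\Big)^k\cdot2(32\gamma)^k=2\Big(\frac{64k^4\gamma}{\sigma^4}\Big)^k=2\cdot4^{-k}.
\]
Taylor's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
By Lemma~\ref{lem:dynpoly} and Observation~\ref{obs:hybrid}, the acceptance probabilities under $\nu_0^U$ and $\nu_1^U$ differ by at most $6/n$. This contradicts Lemma~\ref{lem:dyngap}. Hence $S>S_0=\Omega(n^2/(\alpha^{10}\log^{10}n))$.
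\end{proof}

\section{Deferred Proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:level}]
Let $p_i=\Pr[z_i=1]$ and $\chi_i=(z_i-p_i)/(2p_i(1-p_i))$, so that $D_if=\E[f\chi_i]$. The variables $\chi_i$ are independent and have mean zero. Each has absolute value at most $2$ and ranges over an interval of length at most $8/3$. Choose $s_i\in\{-1,1\}$ with $s_iD_if=|D_if|$, and let $\chi=\frac1r\sum_is_i\chi_i$. Then
\[
\frac1r\sum_i|D_if|=\E[f\chi]\le\gamma\,\E|f|+2\Pr[|\chi|>\gamma].
\]
By Hoeffding's inequality, $\Pr[|\chi|>\gamma]\le2e^{-9\gamma^2r/32}\le2e^{-\gamma^2r/4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Let $\|\cdot\|$ denote the supremum norm on $[0,\tau]$. Markov's inequality for polynomials (see \cite{DL93}) states that $\|g'\|\le(2d^2/\tau)\|g\|$ for every polynomial $g$ of degree at most $d$. So every $g$ of degree less than $k$ satisfies
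\[
|g(1/n)-g(0)|\le\frac{2k^2}{n\tau}\|g\|=2\sigma\|g\|.
\]
By the Hahn--Banach and Riesz representation theorems, there is a signed measure $\xi$ on $[0,\tau]$, of total variation norm at most $2\sigma$, such that $g(1/n)-g(0)=\int g\,d\xi$ for all these $g$. Let $\xi=\xi^+-\xi^-$ be its Jordan decomposition. Taking $g=1$ shows that $\xi^+$ and $\xi^-$ have the same mass $m$, and so $m\le\sigma$. The distributions
\[
\nu_0=\frac{\delta_0+\xi^+}{1+m},\qquad\nu_1=\frac{\delta_{1/n}+\xi^-}{1+m}
\]
have both of the required properties.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:random}]
Reveal the edges of the vertices of $U'$ one vertex at a time, and match greedily. While the matching has fewer than $n/4$ edges, at least $n/2$ vertices of $W'$ are unmatched. The next vertex is then matched with probability at least $1-(1-1/n)^{n/2}\ge1-e^{-1/2}>0.39$. So the probability of ending with fewer than $n/4$ edges is at most $\Pr[\mathrm{Bin}(|U'|,0.39)<n/4]$. This is $o(1)$, since the mean of this binomial variable exceeds $0.29n$.
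\end{proof}

\end{document}
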